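\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conditions}[theorem]{Conditions}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
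\newcommand{\ol}{\overline}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\KS}{KS}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}

\title{Good reduction of Teichm\"uller curves and the degree of a Veech surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(X,\omega)$ be a Veech surface of genus $g$. Its saddle connections determine an integer $N$, which generalizes the number of squares of a square-tiled surface. We prove that the Teichm\"uller curve generated by $(X,\omega)$, together with its cusps and its universal family, has good reduction at every prime $p>\max(N,2g-1)$. The dependence on $N$ is sharp.

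More precisely, we show that the bad primes $p\ge 2g$ divide an explicit product of norms from the trace field, which equals $N!$ in the square-tiled case.
\end{abstract}

\section{Introduction}

\subsection{Teichm\"uller curves}

A classical theorem of Igusa \cite{Ig} says that \textit{a modular curve has good reduction at every prime not dividing its level}. For spaces of branched covers the level is replaced by the degree. By the work of Grothendieck and Fulton \cite{SGA1,Fu} (see also \cite{Be}), covers of degree $N$ behave in characteristic $p>N$ as they do in characteristic $0$.

We consider the same problem for Teichm\"uller curves. Let $\omega\ne0$ be a holomorphic $1$-form on a compact Riemann surface $X$ of genus $g\ge2$, with zeros $z_1,\dots,z_n$ of orders $m_1,\dots,m_n$. One calls $(X,\omega)$ a \textit{Veech surface} if its stabilizer in $\mathrm{SL}_2(\R)$ is a lattice \cite{Ve89}. Its $\GL_2^+(\R)$-orbit then projects to an algebraic curve in the moduli space of curves, called a \textit{Teichm\"uller curve}, and this curve is defined over a number field \cite[\S5]{Mo1}. The traces of the lattice generate a totally real number field $F\subset\R$.

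If $F=\Q$, then $X$ covers a torus with one branch point and the theory of covers applies. If $F\neq\Q$ there is no such cover, and the lattice is not arithmetic. Spreading out shows that almost all primes are good, but does not say which. The problem of locating the bad primes was raised by Bouw--M\"oller \cite{BM} and by Kumar--Mukamel \cite{KM}, who treated finitely many examples in genus two by computing their equations. Good reduction is also a hypothesis in recent work on the non-ordinary points of these curves \cite{BoLi}. Grushevsky--Holmes--M\"oller \cite{GHM} have constructed integral compactifications of the ambient strata of differentials, but the bad primes of the Teichm\"uller curves inside one fixed stratum are unbounded.

We replace the degree of the cover by the following invariant.

\begin{definition}
Let $I\subset F$ be the fractional ideal generated by the numbers $\det(\xi,\eta)/\mathrm{Area}(X,\omega)$, where $\xi,\eta\in\R^2$ are periods of saddle connections. The \textit{degree} of $(X,\omega)$ is $N=\Nm(I)^{-1}$.
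\end{definition}

We shall see that $N$ is a positive integer. It can be read off from any presentation of $(X,\omega)$ by polygons with vertices at the zeros. If $F=\Q$, it is the least degree of a cover of a torus as above.

Fix $\ell\ge3$. Let $M/\Z[1/\ell]$ be the moduli scheme of smooth $n$-pointed curves of genus $g$ with full level $\ell$ structure. Let $\ol M$ be the normalization of the stack $\ol{\mathcal M}_{g,n}$ in $M$; it is a projective scheme \cite[2.24]{dJ96}. Marking the zeros and choosing a level structure, the orbit of $(X,\omega)$ sweeps out an irreducible curve in $M_\C$. We write $C$ for its normalization, and fix a number field $K\subset \C$ which contains $F$ and over which this curve is defined. Let $\ol\cC$ be the normalization of its closure in $\ol M_{\cO_K[1/\ell]}$, and let $\cD\subset\ol\cC$ be the reduced subscheme parametrizing singular curves. We say that $C$ has \textit{good reduction} at a finite place $v\nmid\ell$ of $K$ if $\ol\cC$ is smooth and $\cD$ is \'etale over the local ring of $v$. In particular the compactified curve then has good reduction, its cusps stay distinct, and the universal family acquires no new singular fibers.

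\begin{theorem}\label{thm:large}
Let $(X,\omega)$ be a Veech surface of genus $g$ and degree $N$. Then $C$ has good reduction at every place $v\nmid\ell$ of residue characteristic $p>\max(N,2g-1)$.
\end{theorem}

\begin{remark}
For every $p\ge5$ there is a Veech surface of genus two with $F=\Q$ and $N=p+1$, and another with $F=\Q(\sqrt p)$ and $N=4p$, whose curves have bad reduction above $p$. See Proposition \ref{prop:sharp}.
\end{remark}

\subsection{Primes below the degree}

Our method also applies to smaller primes. Let $r=[F:\Q]$, and let $\sigma_1,\dots,\sigma_r$ be the real embeddings of $F$, with $\sigma_1$ the inclusion. Call $x\in I$ \textit{small} if
\[
x\ne0\qquad\text{and}\qquad |\sigma_1(x)|+\dots+|\sigma_r(x)|\le r .
\]
There are finitely many small elements.

\begin{theorem}\label{thm:main}
Let $v$ be a finite place of $K$, lying over the prime $\fp$ of $F$ and the rational prime $p$. Suppose that $p\ge2g$, that $p\nmid\ell N$, and that $\fp I$ contains no small element. Then $C$ has good reduction at $v$.

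In particular, if $v\nmid\ell$ is a place of bad reduction, then $p$ divides
\begin{equation}\label{eq:product}
(2g-1)!\prod_{x\ \mathrm{small}/\pm1} N\,|\Nm(x)| .
\end{equation}
\end{theorem}

For $F=\Q$ we have $I=\frac1N\Z$, and the product over $x$ is $N!$. When the discriminant $\Delta$ of $F$ is large, there are far fewer than $N$ factors.

\begin{corollary}\label{cor:count}
The number of primes $p\nmid \ell$ above which $C$ has a place of bad reduction is at most $2g+O_r(N\Delta^{-1/2}\log N)$.

In particular, McMullen's Prym--Teichm\"uller curves \cite{Mc06} in genus $3$ and $4$, of fundamental discriminant $D$, have $O(\sqrt D\log D)$ such primes, and none exceeds $4D$.
\end{corollary}

\begin{remark}
Kumar and Mukamel observed that the bad primes in their examples divide $2D\prod_e (D-e^2)/4$, and pointed out the resemblance to the formulas of Gross--Zagier \cite{GZ}. For those surfaces $I=(1/\sqrt D)$, and $(D-e^2)/4$ is the factor of \eqref{eq:product} given by $x=(e+\sqrt D)/(2\sqrt D)$. Theorem \ref{thm:main} shows that a product of this shape controls the bad primes in every genus and for every trace field. Our product has additional factors, and we do not claim that all of its prime divisors are bad.
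\end{remark}

\subsection{Proof outline}

The basic difficulty is that $C$ is not given by a moduli problem with an unobstructed deformation theory, and that we have no local equations for it at the boundary. We get around this by following a single number, the degree of the Hodge line bundle $L$ spanned by $\omega$. In characteristic $0$ this degree is $-\chi(C)/2$, by a theorem of M\"oller. It does not change on reduction mod $p$, where a non-zero Kodaira--Spencer map bounds it from above. The resulting inequality leaves no room for a singular point or for a collision of cusps.

To run this comparison we need two facts:
\begin{enumerate}
\item The form $\omega$ does not vanish identically on any component of the stable reduction of any fiber.
\item The Kodaira--Spencer map of $L$ remains injective on tangent vectors mod $p$.
\end{enumerate}

Statement (2) is a first-order version of Veech's period coordinates \cite{Ve90}. The hypothesis on $\fp$ is used for (1). By M\"oller's work, $X$ maps to an abelian variety $A$ with real multiplication, and all the zeros go to the origin. We show that if $\omega$ vanishes on a component which is not contracted in $A$, then $\fp I$ contains a small element. When $A$ has good reduction, this element records the degrees of the component. This use of positivity is in the spirit of Goren--Lauter's bound for the bad primes of CM curves \cite{GL}. When $A$ degenerates, the element comes from a tropical curve in a real torus, and its size is controlled by the monotonicity formula. Finally, we rule out contracted components by a Riemann--Hurwitz count for a primitive of $\omega$ truncated below degree $p$.

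\subsection{Outline}
Section 2 constructs $A$ and fixes the $p$-adic setting. Section 3 contains two lemmas, on metric graphs and on semistable curves. Statements (1) and (2) are proved in Sections 4 and 5 respectively. Section 6 combines them to prove the theorems, and gives the examples showing sharpness.

\section{Background: Teichm\"uller Curves}

\subsection{Real multiplication}

Write $\cO$ for the ring of integers of $F$ and $\fd$ for its different. Fix one surface $(X_0,\omega_0)$ in the orbit, with set of zeros $Z$, and let
\[
\hol:H_1(X_0,Z;\Z)\to\C=\R^2
\]
be integration of $\omega_0$. By \cite[Appendix]{KS}, we may choose this surface so that $\hol$ takes values in $F^2$, and the absolute periods then span $F^2$ over $\Q$. The area is a sum of determinants of periods, so it lies in $F$. Rescaling the first coordinate, we assume that it is $1$. Let $\Lambda\subset F^2$ be the $\cO$-module generated by the image of $\hol$. Saddle connections generate the relative homology, so $I$ is spanned by $\det(\Lambda,\Lambda)$.

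Any $(X,\omega)$ in the orbit receives an affine homeomorphism from $X_0$, along which we transport $\hol$. Thus the periods of $\omega$ are given by $\hol$ followed by an element of $\GL_2^+(\R)$. Let $V_i\subset H^1(X,\R)$ be spanned by the two coordinates of $\sigma_i\circ\hol$. Let $\ol C$ be the smooth compactification of $C$, and $s$ the number of cusps.

\begin{theorem}[M\"oller {\cite[\S2]{Mo1}, \cite{Mo2}}]\label{thm:moller}\hspace{1em}
\begin{enumerate}
\item The planes $V_i$ are mutually orthogonal, and form sub-variations of Hodge structure over $C$. Their direct sum is defined over $\Q$.
\item The line sub-bundle $L$ of the Hodge bundle on $\ol C$ spanned by $\omega$ satisfies $2\deg L=2g(\ol C)-2+s$.
\item The classes $[z_i-z_j]$ are torsion in the isogeny factor of the Jacobian corresponding to $\bigoplus V_i$.
\end{enumerate}
\end{theorem}

We need an integral form of this theorem. Let $\fn=I^{-1}\fd^{-1}$, which is the dual of $I$ under the trace form. We identify Jacobians with their duals.

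\begin{proposition}\label{prop:A}
Let $(X,\omega)$ lie in the orbit, and let $J$ be the Jacobian of $X$. There exist an abelian variety $A$ of dimension $r$ with an action of $\cO$, a homomorphism $u:J\to A$, and an additive map $\fn\to\NS(A)$, $\nu\mapsto\theta_\nu$, with the following properties. Put $f(x)=u[x-z_1]$, and let $\lambda_\nu:A\to A^\vee$ be the homomorphism attached to $\theta_\nu$.
\begin{enumerate}
\item The $\sigma_i$-eigenspace $H_i\subset H^1_\dR(A)$ has dimension two, and meets $H^0(A,\Omega^1)$ in a line. We have $\omega=f^*\omega_A$ for a holomorphic form $\omega_A\in H_1$, and $f(z_i)=0$ for all $i$.
\item We have $\lambda_{\alpha\nu}=\lambda_\nu\alpha=\alpha^\vee\lambda_\nu$ for $\alpha\in\cO$, and $\deg f^*\theta_\nu=\Tr(\nu)$. If $\nu$ is totally positive, then $\theta_\nu$ is ample. There are classes $\Theta_i\in\wedge^2H_i$ such that $c_1(\theta_\nu)=\sum_i\sigma_i(\nu)\Theta_i$ for all $\nu$.
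\item We have $\fn\subset\cO$ and $u\,u^\vee\lambda_\nu=\nu$. In particular $N=\Delta\Nm(\fn)$ is an integer, and $N\in\fn$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A=(F^2\otimes_\Q\R)/\Lambda$, and let $u$ be induced by $\hol$. Write $x_i,y_i$ for the coordinates on the $i$-th factor of $F^2\otimes\R=(\R^2)^r$. By Theorem \ref{thm:moller}(1), each factor has a complex structure for which $u$ is holomorphic. This gives (1), apart from the last assertion.

A path $c$ from $z_1$ to $z_i$ determines a lift of $f(z_i)$ to $F^2\otimes\R$. The first component of this lift is obtained by integrating $\omega$, so it equals $\hol(c)$. By Theorem \ref{thm:moller}(3) the lift lies in $F^2$, and so is determined by its first component. It is therefore $\hol(c)\in\Lambda$, and $f(z_i)=0$.

Set $\theta_\nu=\sum_i\sigma_i(\nu)\,dx_i\wedge dy_i$. This is the alternating form $\Tr(\nu\det(\cdot,\cdot))$, which has type $(1,1)$ and is integral on $\Lambda$ for $\nu\in\fn$. The $F$-valued cup product of the two coordinates of $\hol$ is the area of $X_0$. Hence $\int_Xf^*(dx_i\wedge dy_i)=\sigma_i(1)=1$. As $f$ is holomorphic, this also shows that $dx_i\wedge dy_i$ is positive on the $i$-th factor. All of (2) follows.

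The same computation and the orthogonality of the $V_i$ show that $u$ carries the intersection form on $(\ker u_*)^\perp\subset H_1(X,\R)$ to $\theta_1$. So $uu^\vee$ is inverse to the quasi-isogeny $\lambda_1$. The dual lattice of $\Lambda$ under $\theta_1$ is $\fn\Lambda$. Since $uu^\vee$ is a homomorphism, we get $\fn\Lambda\subset\Lambda$, which proves (3).
\end{proof}

\subsection{Endomorphisms of the family}

For $\alpha\in\cO$, put $T_\alpha=u^\vee\lambda_{N\alpha}u\in\End(J)$. It acts as $N\sigma_i(\alpha)$ on $V_i$ and as $0$ on the orthogonal complement of $\bigoplus V_i$. It is therefore an endomorphism of the integral variation of Hodge structure, and hence of the family of Jacobians over $C$ \cite[4.4.3]{De}. The $T_\alpha$ are self-adjoint and additive in $\alpha$, and Proposition \ref{prop:A} gives
\begin{equation}\label{eq:T}
T_\alpha T_\beta=NT_{\alpha\beta},\qquad T_\alpha^*\omega=N\sigma_1(\alpha)\,\omega,\qquad T_1[z_i-z_1]=0 .
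\end{equation}

\begin{lemma}\label{lem:rational}
The endomorphisms $T_\alpha$ are defined over $K$.
\end{lemma}

\begin{proof}
We work at the generic point of $C$. Let $J'$ be the identity component of $\ker T_1$, and let $J''$ be its complement with respect to the polarization. If $\omega$ vanishes on an abelian subvariety, then $\hol$ vanishes on its homology at a general complex point of $C$. Thus $J'$ is the largest abelian subvariety on which $\omega$ vanishes. The line spanned by $\omega$ is determined by the marked points, so $J'$ and $J''$ are stable under $\mathrm{Aut}(\C/K)$.

Let $T'$ be a conjugate of $T_\alpha$ under this group. Both have image in $J''$, and both multiply $\omega$ by $N\sigma_1(\alpha)\in K$. So $T'-T_\alpha$ has image in the finite group $J'\cap J''$, and is zero.
\end{proof}

\subsection{The $p$-adic setting}

In Sections 4, 5 and 6.1 we assume the hypotheses of Theorem \ref{thm:main}:

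\begin{conditions}\label{cond}\hspace{1em}
\begin{itemize}
\item $p\ge2g$; in particular $p$ is odd.
\item $p\nmid\ell N$; in particular $p$ is unramified in $F$.
\item $\fp I$ contains no small element.
\end{itemize}
\end{conditions}

Let $R$ be the completed strict henselization of $\cO_K$ at $v$, with fraction field $E$, uniformizer $\varpi$ and algebraically closed residue field $k$. The formation of $\ol\cC$ and $\cD$ commutes with this regular base change, and good reduction may be checked after it. From now on we regard both as schemes over $R$, and we put $\cC=\ol\cC\setminus\cD$.

Choose an isomorphism $\ol E\cong\C$ over $K$. Then Proposition \ref{prop:A} applies to any point of $C$ over a finite extension of $E$, and the objects it provides are defined over a further finite extension. We have $\cO\otimes_\Z R\cong R^r$, and we write $\mathbf e$ for the idempotent corresponding to $\sigma_1$.

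\section{Background: Graphs and Tubes}

\subsection{Balanced graphs}

The next lemma is a case of the monotonicity formula for stationary one-dimensional varifolds \cite{AA}. We include the proof.

\begin{lemma}\label{lem:monotone}
Let $\Xi$ be a lattice in a Euclidean space $V$, and let $\mu$ be the length of its shortest non-zero vector. Let $\Gamma$ be a finite graph with edge lengths $l_e$. Let $\phi:\Gamma\to V/\Xi$ be continuous, and affine with velocity $a_e\in V$ on each oriented edge $e$. Suppose that the outgoing velocities at each vertex sum to zero. Then for every edge $e_0$,
\[
\mu\,|a_{e_0}|\le\sum_e l_e|a_e|^2 .
\]
\end{lemma}

\begin{proof}
We may assume $a_{e_0}\neq0$ and, after translating, that $\phi$ sends the midpoint of $e_0$ to $0$. Let $\tilde\phi:\tilde\Gamma\to V$ be the pullback of $\phi$ along $V\to V/\Xi$, and put
\[
W(\rho)=\int_{|\tilde\phi|<\rho}|\tilde\phi'|^2 .
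\]
This function is continuous and piecewise smooth. The open ball of radius $\mu/2$ embeds in $V/\Xi$, so $W(\mu/2)\le\sum l_e|a_e|^2$.

For all but finitely many $\rho<\mu/2$, the set $|\tilde\phi|=\rho$ consists of finitely many interior points of edges, where the edge crosses the sphere transversally. At such a point let $a$ be the outward velocity and $\psi$ its angle with the radius. The function $|\tilde\phi|^2/2$ has second derivative $|\tilde\phi'|^2$ along edges, and its outgoing derivatives at each vertex sum to zero. Therefore
\[
W(\rho)=\rho\sum|a|\cos\psi,\qquad\text{while}\qquad W'(\rho)=\sum\frac{|a|}{\cos\psi}.
\]
So $W(\rho)/\rho$ is non-decreasing. For small $\rho$, the edge $e_0$ alone contributes $2\rho|a_{e_0}|$ to $W(\rho)$. Hence $W(\mu/2)\ge\mu|a_{e_0}|$.
\end{proof}

\subsection{Counting zeros on a tube}

Let $\cX/R$ be a semistable curve with smooth generic fiber. Let $B\subsetneq\cX_k$ be a connected union of irreducible components, meeting the remaining components in the nodes $y_1,\dots,y_b$. Let $\fB$ be the formal completion of $\cX$ along $B$. Its rigid generic fiber $U$ is the tube of points which specialize into $B$. Let $\beta_j\cong\Spf k[[\tau]]\subset\fB$ be the branch of $\cX_k$ at $y_j$ which does not lie in $B$.

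\begin{lemma}\label{lem:zeros}
Let $\cL$ be a line bundle on $\cX$, and let $h\in H^0(\fB,\cL)$ be non-zero on each $\beta_j$. Then the number of geometric zeros of $h$ on $U$, counted with multiplicity, is
\[
\deg\cL|_B+\sum_j\ord(h|_{\beta_j}).
\]
\end{lemma}

\begin{proof}
Replace $\cX$ by its minimal desingularization and $B$ by its preimage. This changes none of the terms, and the special fiber stays reduced. Write $\operatorname{div}h=D_1+D_2$, where $D_1$ is finite and flat over $R$ and $D_2$ is supported on $B$. The number of zeros is $D_1\cdot\operatorname{div}\varpi$. Since $D_2$ is proper over $k$, we have $D_2\cdot\operatorname{div}\varpi=0$. So the number of zeros is $\operatorname{div}h\cdot\operatorname{div}\varpi$, and the formula follows from $\operatorname{div}\varpi=B+\sum\beta_j$.
\end{proof}

\section{Stable Reduction of Veech Surfaces}

\begin{theorem}\label{thm:stable}
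Let $(X,z_1,\dots,z_n)$ be a point of $C$ over a finite extension of $E$, and let $\cX$ be its stable model as a pointed curve. Then $\omega_{\cX_k}\cong\cO_{\cX_k}(\sum m_iz_i)$.
\end{theorem}

The special fiber does not change under field extension. So, in this section only, we replace $E$ by a finite extension over which the point and the data of Proposition \ref{prop:A} are defined, the $\theta_\nu$ are represented by line bundles, and $A$ is semistable. Let $\cA$ be the N\'eron model of $A$. The ring $\cO$ acts on the character group of the toric part of $\cA_k$, so the toric rank is $0$ or $r$.

Scale $\omega_A$ so that it generates the rank one summand of the invariant differentials of $\cA$ cut out by $\mathbf e$. The invariant differentials of the N\'eron model of $J$ are $H^0(\cX,\omega_{\cX/R})$, so $\omega=u^*\omega_A$ lies in this module. Its pullback by $u^\vee\lambda_N$ is $N\omega_A$, and $p\nmid N$. Hence its reduction $\bar\omega\in H^0(\cX_k,\omega_{\cX_k})$ is non-zero.

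Call an irreducible component of $\cX_k$ \textit{null} if $\bar\omega$ vanishes identically on it. We must show that there are none.

\subsection{Abelian reduction}

Suppose that $\cA$ is an abelian scheme. Then $f$ extends to a morphism $\cX\to\cA$, since resolving its indeterminacy introduces only rational curves, and these are contracted in $\cA$.

\begin{lemma}\label{lem:abelian}
Every null component is contracted by $f$.
\end{lemma}

\begin{proof}
Let $Y$ be the normalization of a component of $\cX_k$, and $f_Y:Y\to\cA_k$ the induced map. The classes $\theta_\nu$ extend to $\cA$, and the ample ones stay ample on $\cA_k$. Since $I$ is dual to $\fn$, there is a unique $x_Y\in I$ with
\[
\deg f_Y^*\theta_\nu=\Tr(\nu x_Y)\qquad\text{for all }\nu\in\fn .
\]
The left side is non-negative for totally positive $\nu$, so $\sigma_i(x_Y)\ge0$ for all $i$. As $\cX_k$ is reduced and $\deg f^*\theta_\nu=\Tr\nu$, we have $\sum_Yx_Y=1$. Thus $0\le\sigma_i(x_Y)\le1$. If $f_Y$ is non-constant then $x_Y\ne0$, and so $x_Y$ is small.

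Now suppose that $Y$ is null, so that $f_Y^*\omega_A=0$. We show that $x_Y\in\fp I$; by Conditions \ref{cond} this will finish the proof. Write $H^1_\dR(\cA/R)=\bigoplus\mathcal H_i$ for the decomposition under $\cO\otimes R$, and consider the $R$-linear map
\[
c_1:\fn\otimes_\Z R\to H^2_\dR(\cA/R)=\wedge^2H^1_\dR(\cA/R).
\]
By Proposition \ref{prop:A}(2), $c_1(\mathbf e\nu)$ lies in $\wedge^2\mathcal H_1$ after inverting $p$. This submodule is a direct summand, so the same holds integrally. Since $\omega_A$ is part of a basis of the rank two module $\mathcal H_1$, we may write $c_1(\mathbf e\nu)=\omega_A\wedge\eta$. Its pullback to $H^2_\dR(Y)=k$ is therefore zero.

On the other hand, $f_Y^*c_1(\theta_\nu)\in k$ is the degree $\Tr(\nu x_Y)$ mod $p$. By $R$-linearity, the pullback of $c_1(\mathbf e\nu)$ is $\sigma_1(\nu x_Y)$ mod $\varpi$. So every element of $\fn x_Y$ has positive valuation at $\fp$. As $\fn I=\fd^{-1}$ is prime to $\fp$, we get $x_Y\in\fp I$.
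\end{proof}

\subsection{Toric reduction}

Suppose now that the toric rank is $r$. We use non-archimedean uniformization, for which see \cite{BL}. Write $A^{\mathrm{an}}=\mathbb T^{\mathrm{an}}/Q$, where $\mathbb T$ is a split torus with cocharacter lattice $P$. Both $P$ and $Q$ are $\cO$-modules of rank one, and the valuation gives an $\cO$-linear injection $\val:Q\to P$.

The period lattice of $A^\vee$ is the character group $P^\vee$, so $\lambda_\nu$ induces a map $\lambda_\nu:Q\to P^\vee$. By trace duality there is a unique pairing $[\ ,\ ]:P\times Q\to I$ with
\[
\lambda_\nu(w)(a)=\Tr(\nu[a,w])\qquad\text{for all }\nu\in\fn .
\]
It is $\cO$-bilinear by Proposition \ref{prop:A}(2). It is not identically zero, so $[a,w]\ne0$ whenever $a$ and $w$ are non-zero.

Since $\lambda_N=N\lambda_1$ is a polarization, the rule $\langle a,\val w\rangle=\lambda_1(w)(a)=\Tr[a,w]$ defines a Euclidean inner product on $P_\R$. The ring $\cO$ acts by self-adjoint operators, so its $r$ eigenlines are orthogonal. The $i$-th components of $a$ and $\val w$ have inner product $\sigma_i([a,w])$. By Cauchy--Schwarz,
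\begin{equation}\label{eq:CS}
\sum_i|\sigma_i([a,w])|\le|a|\cdot|\val w| .
\end{equation}

Let $\Gamma$ be the dual graph of $\cX_k$, where the length $l_e$ of an edge is the thickness of the node. The character group of the toric part of $J$ is $H_1(\Gamma,\Z)$, with monodromy pairing $(\gamma,\gamma')=\sum l_e\gamma_e\gamma'_e$. Define $a_e\in P$ by
\[
u^*\chi=\sum_e\chi(a_e)\,e\in H_1(\Gamma,\Z)\qquad\text{for }\chi\in P^\vee .
\]
As $u^*\chi$ is a cycle, the outgoing vectors $a_e$ at each vertex sum to zero. The Abel--Jacobi map commutes with retraction to the skeleton \cite{BR}. Hence the map
\[
\val\circ f:X^{\mathrm{an}}\to P_\R/\val Q
\]
is the retraction to $\Gamma$ followed by a map $\phi:\Gamma\to P_\R/\val Q$ with velocity $a_e$ on $e$.

\begin{lemma}\label{lem:toric}
If $e$ is a node lying on a null component, then $a_e=0$.
\end{lemma}

\begin{proof}
We have $\lambda_1^{-1}=uu^\vee$, so functoriality of the monodromy pairing shows that the dual norm on $P^\vee_\R$ is
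\[
|\chi|^2=\chi(\val(uu^\vee\chi))=(u^*\chi,u^*\chi)=\sum_{e'}l_{e'}\chi(a_{e'})^2 .
\]
Summing over an orthonormal basis gives $\sum l_{e'}|a_{e'}|^2=r$. Choose $w\in Q\setminus\{0\}$ with $|\val w|$ minimal. Lemma \ref{lem:monotone} gives $|a_e|\cdot|\val w|\le r$. By \eqref{eq:CS}, if $a_e\neq0$ then $[a_e,w]$ is small.

On $\mathbb T$ we have $\omega_A=d\log\chi_1$, where $\chi_1$ generates $\mathbf e(P^\vee\otimes R)$ and $d\log$ is extended $R$-linearly. On the annulus of points specializing to $e$, the map $f$ lifts to $\mathbb T^{\mathrm{an}}$. A character $\chi$ pulls back to a unit of slope $\chi(a_e)$ there, so $\omega$ has residue $\chi_1(a_e)$ on this annulus. Its reduction is the residue of $\bar\omega$ at $e$, which is zero because $e$ lies on a null component. The kernel of $\chi_1:P\to k$ is $\fp P$. Thus $a_e\in\fp P$ and $[a_e,w]\in\fp I$. Conditions \ref{cond} now force $a_e=0$.
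\end{proof}

\subsection{Contracted components}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
If there are no null components, then the divisor of $\omega$ on $\cX$ has no vertical part. It is then $\sum m_iz_i$, and the theorem follows. So suppose that $B$ is a connected component of the union of the null components. Since $\bar\omega\ne0$ we have $B\ne\cX_k$, and we use the notation of Lemma \ref{lem:zeros}. Let $g_B$ be the arithmetic genus of $B$, and $n_B$ the number of marked points in $U$. Stability says that
\begin{equation}\label{eq:stability}
2g_B-2+b+n_B>0 .
\end{equation}

On $\beta_j$ the form $\bar\omega$ is non-zero and has residue zero. So it is a unit times $\tau^{c_j}\,d\tau/\tau$, for some $c_j\ge1$. Lemma \ref{lem:zeros} applied to $\omega$ gives
\begin{equation}\label{eq:omega}
\sum_{z_i\in U}m_i=2g_B-2+b+\sum_jc_j .
\end{equation}
Together with \eqref{eq:stability}, this shows that $n_B\ge1$. Since $b\ge1$, it also shows that $c_j\le2g-1<p$.

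We claim that $f|_U$ extends to a morphism from $\fB$ to the formal group $\hat\cA=\Spf R[[t_1,\dots,t_r]]$. In the abelian case, Lemma \ref{lem:abelian} shows that $f(B)$ is a point. It is the origin, because $B$ contains a marked point. In the toric case, Lemma \ref{lem:toric} shows that $\val\circ f$ is constant on $U$, and it is zero at a marked point. So $f$ maps $U$ into the affinoid torus $\{|\chi|=1\text{ for all }\chi\}$, which embeds in $A^{\mathrm{an}}$. Each $\chi\circ f$ is bounded by $1$, and so is a function on the normal formal scheme $\fB$ \cite[Thm 7.4.1]{dJ95}. Its restriction to the proper connected reduced curve $B$ is constant, and equals $1$ at a marked point. This proves the claim.

Write $\omega_A=\sum_{q\ge1}\omega_q$ on $\hat\cA$, where the coefficients of $\omega_q$ are homogeneous polynomials of degree $q-1$ over $R$. Each $\omega_q$ is closed. Let $G_q$ be its contraction with the Euler vector field $\sum t_a\partial/\partial t_a$, so that $dG_q=q\omega_q$. Put
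\[
h=f^*\Big(\sum_{q<p}G_q/q\Big)\in H^0(\fB,\cO_\fB).
\]
Consider a formal arc in $\fB$ with parameter $\tau$, in either characteristic, whose center is sent to the origin by $f$. Along it we have $h(0)=0$ and $dh\equiv\omega$ mod $\tau^{p-1}d\tau$. Since $m_i+1$ and $c_j$ are less than $p$, the function $h$ has order $m_i+1$ at each $z_i\in U$, and order $c_j$ on $\beta_j$. Lemma \ref{lem:zeros} applied to $h$ gives
\[
\sum_{z_i\in U}(m_i+1)\le\sum_jc_j .
\]
Subtracting \eqref{eq:omega}, we obtain $2g_B-2+b+n_B\le0$. This contradicts \eqref{eq:stability}.
\end{proof}

\section{The Kodaira--Spencer Map mod $p$}

Over $\cC$, the bundle $\Omega^1_{\cX/\cC}(-\sum m_iz_i)$ on the universal curve is trivial on the generic fiber. Since the relative Jacobian is separated, this bundle is pulled back from a line bundle $L$, which is a sub-bundle of the Hodge bundle. The Gauss--Manin connection and the cup product define a linear map
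\[
\KS:L^{\otimes2}\to\Omega^1_{\cC/R},\qquad\omega\otimes\omega\mapsto\langle\nabla\omega,\omega\rangle .
\]

\begin{proposition}\label{prop:open}
The scheme $\cC$ is smooth over $R$, and $\KS$ is an isomorphism at every point of $\cC_k$.
\end{proposition}

\begin{proof}
Tangent spaces are hard to control on a normalization, so we use a different model. Let $\cE\to M_R$ be the scheme of additive maps from $\cO$ to the endomorphisms of the universal Jacobian. Like any scheme of homomorphisms between projective abelian schemes, it is a disjoint union of finite unramified $M_R$-schemes. By Lemma \ref{lem:rational}, the $T_\alpha$ define a map $C_E\to\cE$. Let $\cY$ be the reduced closure of its image. Then $\cY$ is integral and flat of relative dimension one over $R$, and $\cC$ is its normalization.

We define $L$ and $\KS$ on $\cY$ as above. The relations \eqref{eq:T} hold on $\cY$ by density. So $\alpha\mapsto T_\alpha^*/N$ is multiplicative, and its $R$-linear extension sends $\mathbf e$ to a horizontal, self-adjoint idempotent of $H^1_\dR(\cX/\cY)$. The image $H$ of this idempotent contains $L$, and has rank two, as one sees over $\C$. The cup product is perfect and alternating on $H$. Thus $\KS$ vanishes on a tangent vector exactly when $\nabla$ preserves $L$ in that direction.

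\begin{lemma}\label{lem:tangent}
Let $S=\Spec k[\epsilon]$ with $\epsilon^2=0$, and let $S\to\cY_k$ be a tangent vector on which $\KS$ vanishes. Then this tangent vector is zero.
\end{lemma}

\begin{proof}
Let $(X,z_i)$ and $J$ be the induced families over $S$, with closed fibers $X_k$ and $J_k$. Since $p$ is odd, $\Omega^1_{S/k}=k\,d\epsilon$. If $\omega$ generates $L$, then $\nabla\omega=c\,\omega\,d\epsilon$ for some $c\in k$. Replacing $\omega$ by $(1-c\epsilon)\omega$, we may assume that $\nabla\omega=0$.

View $\omega$ as a relative form on $J$. The obstruction to lifting it to an absolute form $\tilde\omega\in H^0(J,\Omega^1_{J/k})$ is the image of $\nabla\omega$ in $H^1(J_k,\cO_{J_k})\,d\epsilon$, so a lift exists. We have $d\tilde\omega=d\epsilon\wedge\eta$, where $\eta\in H^0(J_k,\Omega^1)$ represents $\nabla\omega$. Global $1$-forms inject into $H^1_\dR(J_k)$, so $\tilde\omega$ is closed. Subtracting a constant multiple of $d\epsilon$, we arrange that $\tilde\omega$ pulls back to zero along the zero section.

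Let $\gamma$ be the pullback of $\tilde\omega/N$ under the map $X\to J$, $x\mapsto T_1[x-z_1]$. By \eqref{eq:T}, $\gamma$ is a closed absolute form on $X$ which lifts $\omega$, and $z_i^*\gamma=0$ for all $i$.

Trivialize the pointed deformation $(X,z_i)$ over the members $U_a$ of an affine cover of $X_k$. Let $h_a\in H^0(U_a,\cO_{X_k})$ be the coefficient of $d\epsilon$ in $\gamma$. If $z_i\in U_a$, and $\tau$ is a local coordinate on $X_k$ at $z_i$, then
\[
\gamma=(\varphi_0(\tau)+\epsilon\varphi_1(\tau))\,d\tau+h_a(\tau)\,d\epsilon ,
\]
where $\varphi_0+\epsilon\varphi_1$ is a unit times $\tau^{m_i}$. Closedness gives $h_a'=\varphi_1$, and $z_i^*\gamma=0$ gives $h_a(0)=0$. As $m_i<p$, it follows that $\tau^{m_i+1}$ divides $h_a$. So the vector field $\xi_a$ on $U_a$ defined by $\omega(\xi_a)=h_a$ is regular, and vanishes at the marked points.

Let $\xi_{ab}$ be the cocycle of vector fields comparing the trivializations. Changing the trivialization by $\xi_{ab}$ changes the coefficient of $d\epsilon$ in $\gamma$ by $\omega(\xi_{ab})$. So, up to an overall sign, $\xi_{ab}=\xi_a-\xi_b$. The deformation of $(X,z_i)$ is therefore trivial, and the tangent vector maps to zero in $M$. Since $\cY\to M_R$ is unramified, it is zero.
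\end{proof}

By the lemma, $\KS$ embeds the tangent space at each closed point of $\cY_k$ in a line. Since $\cY_k$ has pure dimension one, it is smooth, and $\KS$ is an isomorphism along it. By flatness $\cY$ is smooth over $R$ near $\cY_k$, so it agrees there with its normalization $\cC$. The generic fiber of $\cC$ is a normal curve in characteristic $0$, and the proposition follows.
\end{proof}

\section{Main Argument}

\subsection{Comparing Hodge degrees}

By the reductions of \S2.3, Theorem \ref{thm:main} comes down to the following statement.

\begin{theorem}\label{thm:local}
Under Conditions \ref{cond}, $\ol\cC$ is smooth over $R$ and $\cD$ is finite \'etale over $R$.
\end{theorem}

\begin{proof}
Let $\pi:\cX\to\ol\cC$ be the universal stable pointed curve. We begin by extending $L$ to $\ol\cC$. Every closed point of $\ol\cC$ is the specialization of a point of $C$ over a finite extension of $E$. By Theorem \ref{thm:stable}, the bundle $\omega_\pi(-\sum m_iz_i)$ is trivial on every closed fiber. It therefore defines a section of the open subgroup $\Pic^0_{\cX/\ol\cC}$ of the Picard functor, which is a separated scheme \cite[9.4, Thm 1]{BLR}. This section is generically zero, and hence zero. Thus
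\begin{equation}\label{eq:L}
\omega_\pi\cong\pi^*L\otimes\cO_\cX\Big(\sum m_iz_i\Big)
\end{equation}
for a line bundle $L$ on $\ol\cC$. The induced map $L\to\pi_*\omega_\pi$ is non-zero on every fiber, so $L$ extends the bundles of Theorem \ref{thm:moller} and \S5.

Next we show that $\cD$ contains no component of $\ol\cC_k$. Let $Y$ be the normalization of a component, and let $\kappa$ be the self-intersection of $\omega_\pi(\sum z_i)$ on $\cX_Y$. This bundle is trivial along each $z_i$ and has degree $2g-2+n$ on the fibers, so \eqref{eq:L} gives
\[
\kappa=(2g-2+n)\deg L|_Y .
\]
The class $\kappa$ is ample on $\ol{\mathcal M}_{g,n}$ \cite{Co}, and $Y$ is finite over this stack. So $\deg L|_Y>0$. If $Y$ mapped into $\cD$, then after a finite cover of $Y$ there would be a section of $\cX_Y$ consisting of nodes, with a choice of branch. This section misses the $z_i$, and the residue trivializes $\omega_\pi$ along it. By \eqref{eq:L} we would have $\deg L|_Y=0$, a contradiction.

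It follows from Proposition \ref{prop:open} that $\ol\cC_k$ is smooth away from the finite set $\cD(k)$. It has no embedded points because $\ol\cC$ is normal, so it is reduced. Moreover, $\cD$ is the support of a Cartier divisor, namely the pullback of the boundary of $\ol{\mathcal M}_{g,n}$. So it has pure codimension one, and is the closure of the cusps. For $x\in\cD(k)$, let $s_x\ge1$ be the number of geometric cusps specializing to $x$. Let $b_x$ be the number of branches of $\ol\cC_k$ at $x$, and let $\delta_x\ge b_x-1$ be its delta invariant.

Let $Y_j$ be the normalizations of the components of $\ol\cC_k$, and let $S_j\subset Y_j$ be the reduced preimage of $\cD$. Up to sign, $\KS(\omega\otimes\omega)$ is the pullback of the quadratic differential $\omega^2$ under the standard identification of $\pi_*(\omega_\pi^{\otimes 2}(\sum z_i))$ with the logarithmic cotangent bundle of $\ol{\mathcal M}_{g,n}$. So $\KS$ extends to a map $L^{\otimes2}|_{Y_j}\to\Omega^1_{Y_j}(S_j)$. By Proposition \ref{prop:open} this map is non-zero, whence
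\[
2\deg L|_{Y_j}\le2g(Y_j)-2+\#S_j .
\]
The degree of $L$ is the same on both fibers of $\ol\cC$. Summing over $j$ and applying Theorem \ref{thm:moller}(2), we obtain
\[
2g(\ol C)-2+\sum_xs_x\ \le\ \sum_j(2g(Y_j)-2)+\sum_xb_x .
\]
The arithmetic genus is also the same on both fibers, so $2g(\ol C)-2=\sum_j(2g(Y_j)-2)+2\sum_x\delta_x$. Therefore
\[
0\ \ge\ \sum_x(2\delta_x+s_x-b_x)\ \ge\ \sum_x\big(\delta_x+(s_x-1)\big).
\]
We conclude that $\delta_x=0$ and $s_x=1$ for every $x$. The first equality says that $\ol\cC_k$ is smooth, and so $\ol\cC$ is smooth over $R$. The second says that the finite flat scheme $\cD$, of degree $s$, has $s$ points in its special fiber. It is therefore \'etale.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:large}]
The first assertion of Theorem \ref{thm:main} is Theorem \ref{thm:local}. If $x$ is small, then $N|\Nm(x)|$ is the norm of the integral ideal $xI^{-1}$, and it is divisible by $p$ when $x\in\fp I$. The element $1$ lies in $I$ by Proposition \ref{prop:A}(3). It is small, and contributes the factor $N$. This proves the assertion about \eqref{eq:product}.

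By the inequality of arithmetic and geometric means, a small element has $|\Nm(x)|\le1$. So every prime factor of \eqref{eq:product} is at most $\max(N,2g-1)$, which is Theorem \ref{thm:large}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
The lattice $I\subset\R^r$ has covolume $\Delta^{1/2}/N$. Its dual $\fn$ lies in $\cO$, and so has no non-zero vector of length less than $1$. By Mahler's transference theorem, $I$ has a fundamental domain of diameter $O_r(1)$. Hence there are $O_r(N\Delta^{-1/2})$ small elements. Each contributes at most $\log_2N$ primes to \eqref{eq:product}.

For McMullen's curves, $\omega$ has a single zero, $\bigoplus V_i$ is the anti-invariant part of $H^1(X,\R)$ under the Prym involution, and $\Delta=D$. The lattice $H^1(X,\Z)^-$ is stable under $\cO$, so $\Lambda$ is its dual. The intersection form on $H^1(X,\Z)^-$ has type $(1,2)$ in genus $3$ and $(2,2)$ in genus $4$, and its determinant is $[\Lambda:\fn\Lambda]=\Nm(\fn)^2$. So $N=2D$ and $N=4D$ respectively.
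\end{proof}

\subsection{Sharpness}

\begin{proposition}\label{prop:sharp}
Let $p\ge5$ be a prime not dividing $\ell$, and let $t\in\{1,\sqrt p\}$. Place a $t\times t$ square on top of a $p\times1$ rectangle to form an L-shaped polygon, and glue opposite sides. The result is a Veech surface of genus two, of degree $p+1$ if $t=1$ and of degree $4p$ if $t=\sqrt p$. Its curve $C$ has bad reduction at every place above $p$.
\end{proposition}

\begin{proof}
For $t=1$ the surface is tiled by $p+1$ squares and has period lattice $\Z^2$. For $t=\sqrt p$ it is one of the Veech surfaces of Calta and McMullen \cite{Ca,Mc03}. Its periods generate $\sqrt p\,\cO\oplus\cO$ and its area is $2p$, so $I=(2\sqrt p)^{-1}\cO$. This gives the degrees.

The horizontal direction has two cylinders, of circumferences $p$ and $t$. The stable curve at the corresponding cusp is $\mathbb P^1$ with the pairs of points $\pm p$ and $\pm t$ glued, and with the double zero at $\infty$; see \cite[\S3]{BM}.

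Suppose that $C$ had good reduction. The cusp then extends to a section of $\ol\cC$ over $R$, which is the only branch of $\cD$ through its closed point. The smoothing parameter of any node of the fiber at that point vanishes along a divisor contained in $\cD$, and hence along the section. So every node persists along the section, and the five points $\infty,\pm p,\pm t$ remain distinct mod $\varpi$ in a suitable affine coordinate. The ratio of differences $2p/2t$ is then a unit, which is false.
\end{proof}

\end{document}
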